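\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cl}[thm]{Claim}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\res}{res}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\textsc{Opt}}
\newcommand{\maxlf}{\textsc{Max-LF}}

\title{Approximating the asymmetric and symmetric\\ $(1,2)$-traveling salesman problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{$(1,2)$-Traveling Salesman} problem asks for a shortest tour when every distance is one or two. The best published approximation factors are $5/4$ for asymmetric distances (Bl\"aser, 2004) and $8/7$ for symmetric distances (Berman and Karpinski, 2006). For every fixed $\eps>0$, we give deterministic polynomial-time algorithms with factor $6/5+\eps$ in the asymmetric case and $12/11+\eps$ in the symmetric case. Both come from one algorithm for the \emph{Maximum Linear Forest} problem, which has factor $4/5-\eps$ in directed graphs and $10/11-\eps$ in undirected graphs.

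One step of the analysis resembles an exchange argument that Bai, B\'erczi, Cs\'aji and Schwarcz used for properly colored forests. The algorithm is a local search with improvements of logarithmic size. We show that this size is needed: in directed graphs, improvements of sublogarithmic size do not beat the known factor $3/4$.
\end{abstract}

\section{Introduction}

An instance of the \emph{Asymmetric $(1,2)$-Traveling Salesman} problem ($(1,2)$-ATSP) is a complete digraph whose arcs have length $1$ or $2$, and a Hamiltonian cycle of minimum length is sought. The same question for complete undirected graphs is denoted by $(1,2)$-TSP. A \emph{linear forest} of a graph or digraph is the edge set of a family of vertex-disjoint (directed) paths, and the \emph{Maximum Linear Forest} problem (\maxlf), also called Maximum Path Cover, asks for one with as many edges as possible. On $n$ vertices, a linear forest made of $x$ edges of length $1$ extends to a tour of length at most $2n-x$, so algorithms for \maxlf{} give algorithms for the two tour problems.

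These problems are among the basic special cases of the metric traveling salesman problem, and their approximation factors have stood for twenty years. Our main goal is to get below the factor $5/4$ for $(1,2)$-ATSP. The method also applies to undirected graphs, and we treat the two settings together.

\subsection{Related work and connections}

\paragraph{Asymmetric distances.}
Vishwanathan~\cite{Vis} gave a $17/12$-approximation for $(1,2)$-ATSP by way of the \emph{maximum} tour problem with weights $0$ and $1$, which we denote by Max-$(0,1)$-ATSP. Bl\"aser and Siebert~\cite{BS} reached $4/3$. Bl\"aser~\cite{Bla} then found a $3/4$-approximation for Max-$(0,1)$-ATSP, which yields the factor $5/4$. Paluch~\cite{Pal} later obtained the same guarantee with a faster, combinatorial algorithm. Explicit constant inapproximability bounds for both problems appear in Karpinski and Schmied~\cite{KS}.

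\paragraph{Symmetric distances.}
Papadimitriou and Yannakakis~\cite{PY} proved that $(1,2)$-TSP is MAX-SNP-hard and gave a $7/6$-approximation. Berman and Karpinski~\cite{BK} obtained $8/7$, together with the factor $6/7$ for undirected \maxlf, by a local search that changes a bounded number of edges at a time. Adamaszek, Mnich and Paluch~\cite{AMP} reached $8/7$ with a better running time. Zhong~\cite{Zho} showed that neither $k$-Opt nor the local search of~\cite{BK} has a factor below $11/10$, for any fixed bound on the number of changed edges. Approximation within a factor below $2639/2634$ is NP-hard by recent work of Liu, Spalding-Jamieson and Zheng~\cite{LSZ}.

\paragraph{Properly colored forests.}
Bai, B\'erczi, Cs\'aji and Schwarcz~\cite{BBCS} studied maximum-size properly colored forests, which generalize undirected linear forests. They use $(1,2)$-TSP to prove hardness results and give no algorithm for it. Their algorithms rest on the following argument~\cite[Lemma 4.1]{BBCS}. Among the optimal forests, choose one that shares the most edges with a fixed union of monochromatic matchings. If it missed a vertex covered by the matchings, then one exchange at that vertex would keep its size and increase the overlap. This disposes of one-vertex components, and local improvements are then directed at the remaining small components.

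\paragraph{Local search.}
Noguchi and Terao~\cite{NT} analyze local search for square-free $2$-matchings by performing many distant exchanges at once and carrying an improving set back through the rounds. Our Lemma~\ref{lem:rounds} is an argument of this kind. Improvements of logarithmic size go back to Berman and F\"urer~\cite{BF} and Halld\'orsson~\cite{Hal}. For set packing, Sviridenko and Ward~\cite{SW} and Cygan~\cite{Cyg} showed how to find suitably thin improvements of this size in polynomial time, using the color coding of Alon, Yuster and Zwick~\cite{AYZ}. Section~\ref{sec:prep} adapts two of Cygan's lemmas to our setting.

\subsection{Our results}

Approximation factors are at least $1$ for minimization problems and at most $1$ for maximization problems. Table~\ref{tab} lists our guarantees. All algorithms are deterministic and run in polynomial time for fixed $\eps>0$, although the exponent grows very fast with $1/\eps$. The factor for $(1,2)$-TSP lies below Zhong's bound of $11/10$ for improvements of bounded size.

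\begin{table}[h]
\centering
\begin{tabular}{lll}
\toprule
Problem & Previous factor & New factor\\
\midrule
$(1,2)$-ATSP & $5/4$ \cite{Bla} & $6/5+\eps$ (Cor.~\ref{cor:tours})\\
Max-$(0,1)$-ATSP & $3/4$ \cite{Bla,Pal} & $4/5-\eps$ (Cor.~\ref{cor:tours})\\
$(1,2)$-TSP & $8/7$ \cite{BK,AMP} & $12/11+\eps$ (Cor.~\ref{cor:tours})\\
Undirected \maxlf & $6/7$ \cite{BK} & $10/11-\eps$ (Thm.~\ref{thm:main})\\
\bottomrule
\end{tabular}
\caption{Approximation factors.}\label{tab}
\end{table}

The analysis has two steps. First, we apply an exchange argument, similar to that of~\cite{BBCS}, to the ends of the paths of a locally optimal solution, with an optimal solution $H$ as the reference. When the overlap with $H$ can no longer be increased, the edges of $H$ at the end of a path must return to that path and close a cycle. Second, we cut such cycles off their paths and reopen them elsewhere. Each cut loses one edge, but it exposes new path ends that edges of $H$ can join. If the joins outnumber the cuts by a linear amount, then logarithmically many of them already give an improvement, and the algorithm finds one. Otherwise a counting argument bounds $|H|$.

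\paragraph{Paper organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:limits} shows that small improvements are not enough in digraphs. In Section~\ref{sec:alg} we develop the tools, analyze the algorithm for \maxlf, and derive the results on tours. Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Basic notation.}
We write $[s]=\{1,\dots,s\}$, use $\sd$ for symmetric difference, and take logarithms to base $2$. The input $G=(V,E)$ has $n\ge2$ vertices. It is either a simple undirected graph or a digraph without loops and parallel arcs; opposite arcs are allowed. Arcs are also called edges. In a digraph, paths and cycles are directed, but \emph{distances always ignore directions}. A single vertex is a path. For $F\subseteq E$, the set of endpoints of the edges in $F$ is $V(F)$.

\paragraph{Ports and packings.}
In an undirected graph, every vertex is a \emph{port} of capacity $2$, used by the edges incident with it. In a digraph, every vertex has an \emph{in-port} and an \emph{out-port} of capacity $1$, and an edge $uv$ uses the out-port of $u$ and the in-port of $v$. We write $\capa(x)$ for the capacity of a port $x$ and $d_F(x)$ for the number of edges of $F$ that use it.

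A set $F\subseteq E$ is a \emph{packing} if $d_F(x)\le\capa(x)$ for every port $x$. The components of $(V,F)$ are then paths and cycles, and exactly $n-|F|$ of them are paths. The \emph{end ports} of an undirected path are its end vertices. Those of a directed path are the in-port of its first vertex and the out-port of its last vertex. Thus $d_F(x)<\capa(x)$ holds exactly at the end ports of the paths of $F$.

\paragraph{Improvements.}
Fix an integer $L\ge2$. A packing is \emph{feasible} if it has no cycle with at most $L$ edges. An \emph{improvement} of a feasible set $F$ is a feasible set $F^+$ with $|F^+|>|F|$. It is \emph{$w$-narrow} if there is a set $S\subseteq V$ with $|S|\le w\log n$ such that
\begin{itemize}
\item[(N1)] $S$ contains every vertex within distance $L+1$ of $V(F\sd F^+)$ in $(V,F\cup F^+)$, and
\item[(N2)] $S$ has an ordering in which any two vertices joined by an edge of $F\cup F^+$ are at most $w$ positions apart.
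\end{itemize}

\paragraph{Perfect hashing and girth.}
We use two known results.

\begin{thm}[Naor, Schulman and Srinivasan~\cite{NSS}]\label{thm:hash}
For $s\le n$, one can construct in time $2^{O(s)}n\log n$ a family of $2^{O(s)}\log n$ maps $V\to[s]$ such that on every $s$-element subset of $V$ at least one of the maps is injective.
\end{thm}

\begin{thm}[Erd\H{o}s and Sachs~\cite{ES}]\label{thm:girth}
For infinitely many $m$, there is a connected $4$-regular graph with $m$ vertices and girth $\Omega(\log m)$.
\end{thm}

\section{Limits of small improvements}\label{sec:limits}

The following example is a directed counterpart of Zhong's construction~\cite{Zho}. It explains our choice of neighborhood and is not used later.

\begin{thm}\label{thm:limits}
For infinitely many $n$, there is a Hamiltonian digraph on $n$ vertices with a linear forest $F$ of size $3n/4$ such that every improvement of $F$ has $\Omega(\log n)$ edges outside $F$.
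\end{thm}
\begin{proof}
Let $K$ be a graph from Theorem~\ref{thm:girth}, with $m$ vertices and girth $g$. Replace each vertex $z$ by a block consisting of the path $z_1z_2z_3z_4$ and the two backward edges $z_2z_1$ and $z_4z_3$. Let $F$ be the union of these $m$ paths. An Euler tour of $K$ visits each $z$ twice. Assign $z_2z_1$ to one visit and $z_4z_3$ to the other. For every two consecutive visits of the tour, add an \emph{external} edge from the head of the first assigned edge to the tail of the second. The backward and external edges form a Hamiltonian cycle on $n=4m$ vertices.

A feasible set has at most three edges inside a block. If it has three, then they form the path $z_1z_2z_3z_4$, which occupies every port of the block used by an external edge. Suppose that a feasible set has $k<g$ external edges. These correspond to a forest in $K$, so they meet at least $k$ blocks. Hence the set has at most $(3m-k)+k=|F|$ edges.
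\end{proof}

\section{Approximation algorithms}\label{sec:alg}

Throughout this section, let
\[
\kappa=\begin{cases}1&\text{if $G$ is directed,}\\4&\text{if $G$ is undirected,}\end{cases}
\qquad\text{and}\qquad \alpha=\frac{2\kappa+2}{2\kappa+3}.
\]
Thus $\alpha=4/5$ for digraphs and $\alpha=10/11$ for undirected graphs. The two settings need separate arguments only in Lemma~\ref{lem:ends}.

\subsection{Preparations}\label{sec:prep}

We first show that narrow improvements can be searched for efficiently.

\begin{lem}\label{lem:search}
For fixed $L$ and $w$, there is a polynomial-time algorithm that, given a feasible set $F$, either returns an improvement of $F$ or correctly reports that $F$ has no $w$-narrow improvement.
\end{lem}
\begin{proof}
A \emph{pattern} consists of an integer $s\le\min\{n,w\log n\}$ and two edge sets $A,B$ on $[s]$ such that $B$ is feasible, $|B|>|A|$, and the ends of each edge differ by at most $w$. There are $n^{O(w^2)}$ patterns. Let $I$ be the set of elements within distance $L$ of $V(B\setminus A)$ in $([s],A\cup B)$. A \emph{copy} of the pattern is an injection $\varphi\colon[s]\to V$ such that $\varphi(A)\subseteq F$, $\varphi(B)\subseteq E$, and each $i\in I$ meets as many edges of $A$ as $\varphi(i)$ meets edges of $F$.

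Given a copy, let $F^+=(F\setminus\varphi(A))\cup\varphi(B)$. At the vertices of $\varphi(I)$, the set $F$ coincides with $\varphi(A)$, and so $F^+$ coincides with $\varphi(B)$. The edges of $\varphi(B\setminus A)$ have both ends in $\varphi(I)$. Therefore $F^+$ is a packing of size $|F|-|A|+|B|>|F|$. A cycle of $F^+$ with at most $L$ edges would contain an edge of $\varphi(B\setminus A)$. Following the cycle from that edge, we never leave $\varphi(I)$, so the cycle would be the image of a cycle of $B$. As $B$ is feasible, $F^+$ is an improvement.

Conversely, let $F^+$ be a $w$-narrow improvement, and number $S$ as in (N2). The edges of $F$ and of $F^+$ induced by $S$ form a pattern, and by (N1) the numbering gives a copy of it.

It remains to find a copy of a given pattern. For each map of Theorem~\ref{thm:hash}, viewed as a coloring of $V$, we look for a copy whose vertices have distinct colors. We choose $\varphi(1),\dots,\varphi(s)$ in this order by dynamic programming, storing only the last $w$ images and the set of colors used. This information suffices to check all conditions on the next image, and each step has at most $2^sn^w\le n^{2w}$ states.
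\end{proof}

The next lemma will supply narrow improvements. Its proof follows the pruned breadth-first search of~\cite{Cyg}.

\begin{lem}\label{lem:dense}
For every $\eta>0$ and $\Lambda\ge1$ there is an integer $\beta\ge1$ with the following property. Let $X$ be a nonempty loopless multigraph with maximum degree at most $\Lambda$ and at least $(1+\eta)|V(X)|$ edges. Suppose that some pairs of nodes are in \emph{conflict}, each node with at most $\Lambda$ others. Then there is a set $Y\subseteq V(X)$, with an integer \emph{level} for each of its nodes, such that
\begin{itemize}
\item[(a)] $Y$ induces more than $|Y|$ edges, and $|Y|\le4\beta\log|V(X)|+8$;
\item[(b)] each level contains at most four nodes of $Y$;
\item[(c)] the levels of any two conflicting nodes of $Y$ differ by at most $\beta$.
\end{itemize}
\end{lem}
\begin{proof}
Choose $\beta$ with $(1+\eta/2)^\beta\ge\max\{2,2\Lambda^2/\eta\}$. Replace $X$ by a minimal nonempty induced subgraph that satisfies the density assumption. Then every node set $Z$ is incident with at least $(1+\eta)|Z|$ edges, since otherwise we could delete $Z$.

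We grow a tree from an arbitrary root of level $0$. In stage $i=0,1,\dots$ we scan, one at a time, the unscanned edges $yz$ with $y$ of level $i$. If $z$ is already in the tree, the edge is \emph{extra}. If $z$ is outside the tree and conflicts with a node of level at most $i-\beta$, the edge is \emph{rejected}. Otherwise we add $yz$ to the tree and give $z$ level $i+1$. We stop as soon as two extra edges have been found. By construction, the levels of conflicting tree nodes differ by at most $\beta$.

Let $n_i$ be the number of nodes of level at most $i$, with $n_i=0$ for $i<0$. If stage $i$ is completed, then all edges incident with these $n_i$ nodes have been scanned. Among them, $n_{i+1}-1$ are tree edges, at most one is extra, and at most $\Lambda^2n_{i-\beta}$ are rejected. Hence
\[
n_{i+1}\ge(1+\eta)n_i-\Lambda^2n_{i-\beta}.
\]
This gives $n_{i+1}\ge(1+\eta/2)n_i$ by induction, because the earlier inequalities imply $\Lambda^2n_{i-\beta}\le\eta n_i/2$. Thus $n_i\ge2^{i/\beta}$ whenever stage $i$ is reached, and the process stops in a stage $i\le\beta\log|V(X)|$.

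Let $Y$ consist of the nodes on the tree paths from the root to the ends of the two extra edges. It has at most four nodes on each of the levels $0,\dots,i+1$, and it induces at least $(|Y|-1)+2$ edges.
\end{proof}

\subsection{Exchanges toward a reference solution}\label{sec:exchange}

Fix a feasible set $F_0$ and a nonempty linear forest $H$. Let $\Gamma$ be the graph with edge set $F_0\cup H$ and vertex set $V(F_0\cup H)$, and let $\nu=|V(\Gamma)|$. From now on, distances are measured in $\Gamma$, and subsets of $E(\Gamma)$ are regarded as spanning subgraphs of $\Gamma$. Every vertex has at most four neighbors, so a ball of radius $r$ has at most $5^r$ vertices.

Let $F\subseteq E(\Gamma)$ be feasible. An \emph{exchange} for $F$ at a vertex $v$ is a set $D\subseteq E(\Gamma)$ such that every vertex of $V(D)$ is within distance $L+1$ of $v$, the set $F\sd D$ is feasible, and
\[
|F\sd D|=|F|,\qquad |(F\sd D)\cap H|>|F\cap H|.
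\]
We call $v$ \emph{active} for $F$ if there is such a set.

Much as in~\cite{BBCS}, we would like to perform exchanges until none is left. A global optimum stays optimal under exchanges, but a local optimum need not stay locally optimal. We therefore use a bounded number of parallel rounds (compare~\cite{NT}).

\begin{lem}\label{lem:rounds}
Let $T=L\cdot5^{3L+2}$ and $R=(3L+2)T$. There is a feasible set $F\subseteq E(\Gamma)$ with $|F|=|F_0|$ such that
\begin{itemize}
\item[(a)] at most $\nu/L$ vertices are active for $F$;
\item[(b)] for every improvement $F^+\subseteq E(\Gamma)$ of $F$, there is an improvement $F_0^+\subseteq E(\Gamma)$ of $F_0$ such that every vertex of $V(F_0\sd F_0^+)$ is within distance $R$ of $V(F\sd F^+)$.
\end{itemize}
\end{lem}
\begin{proof}
Feasibility is local in the following sense.
\begin{itemize}
\item[$(*)$] Let $F_1,F_2,D\subseteq E(\Gamma)$, where $F_1$, $F_2$ and $F_1\sd D$ are feasible. If $F_1$ and $F_2$ agree on all edges with an end within distance $L$ of $V(D)$, then $F_2\sd D$ is feasible. Moreover, $D$ adds and deletes the same edges in both cases.
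\end{itemize}
Indeed, an overloaded port or a cycle with at most $L$ edges in $F_2\sd D$ would involve an edge of $D$, and so it would also occur in $F_1\sd D$.

Call edge sets $D$ and $D'$ \emph{close} if $V(D)$ and $V(D')$ are at distance at most $L$. Start from $F_0$, and perform the following round while more than $\nu/L$ vertices are active. Greedily choose more than $\nu/T$ active vertices at pairwise distances greater than $3L+2$, and take an exchange at each of them. No two of these exchanges are close, so by $(*)$ we can apply them one after another. A round increases the overlap with $H$ by more than $\nu/T$. Since $|H|<\nu$, there are at most $T$ rounds. The final set $F$ satisfies (a).

For (b), list the applied exchanges in order as $D_1,\dots,D_m$, and let $D_{m+1}=F\sd F^+$. Select $D_{m+1}$. Then, for $i=m,\dots,1$, select $D_i$ if it is close to a selected $D_j$ with $j>i$. Such a $D_j$ belongs to a later round or equals $D_{m+1}$, and all of $V(D_i)$ is within distance $3L+2$ of $V(D_j)$. Consequently all vertices of the selected sets are within distance $R$ of $V(D_{m+1})$.

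Now apply only the selected sets to $F_0$, in their original order. No set omitted before a selected $D_j$ is close to $D_j$. By $(*)$, each selected set therefore preserves feasibility and changes the size as it did in the full sequence. The result $F_0^+$ has size $|F_0|+|F^+|-|F|>|F_0|$.
\end{proof}

We next describe the paths at which no exchange is possible. A \emph{best path} on $U\subseteq V(\Gamma)$ is a Hamiltonian path of $\Gamma[U]$ with the largest possible number of edges of $H$. Every cycle has an edge outside $H$, and hence
\begin{equation}\label{eq:noclose}
\text{no edge of $H$ closes a best path on $U$ into a cycle through all of $U$.}
\end{equation}
We call $U$ \emph{closed} if it has a best path and every edge of $H$ that uses an end port of some best path on $U$ has both ends in $U$. The \emph{deficiency} $\df(U)$ is the sum of $\capa(x)-d_H(x)$ over the ports $x$ of the vertices in $U$. Note that $\df(V(\Gamma))=2(\nu-|H|)$.

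\begin{lem}\label{lem:ends}
Let $U$ be closed with $\df(U)\le1$. Then there are a best path $Q$ on $U$ and $2-\df(U)$ disjoint proper subsets of $U$ such that each of these sets $W$ is an initial or final segment of $Q$, and $\Gamma[W]$ has a Hamiltonian path with at least $\kappa$ edges of $H$.
\end{lem}
\begin{proof}
A closed one-vertex set meets no edge of $H$ and has deficiency $2$, so $m=|U|\ge2$. Let $Q=v_1\dots v_m$ be a best path. A \emph{front chord} is an edge of $H\setminus Q$ using the end port at $v_1$, and a \emph{back chord} is one using the end port at $v_m$. As $U$ is closed, the other end of a chord is some $v_k$, and we call $k$ its \emph{index}. A front chord exists if $\df(\{v_1\})=0$, and a back chord exists if $\df(\{v_m\})=0$.

Let $j$ be the largest index of a front chord, or $0$ if there is none. Let $i$ be the smallest index of a back chord, or $m+1$ if there is none. By~\eqref{eq:noclose}, we have $j<m$ and $i>1$. Put $W=\{v_1,\dots,v_j\}$ and $W'=\{v_i,\dots,v_m\}$, and choose $Q$ to maximize $|W|+|W'|$.

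Consider a front chord of index $k$. We claim that $v_kv_{k+1}\notin H$. In a digraph this holds because the chord $v_kv_1$ uses the out-port of $v_k$. In an undirected graph we have $k\ge3$, and we consider the P\'osa rotation~\cite{Pos}
\[
Q_k=v_{k-1}\dots v_1\,v_k\dots v_m.
\]
It replaces $v_{k-1}v_k$ by the chord. Since $Q$ is best, $v_{k-1}v_k\in H$ and $Q_k$ is best as well. The two edges of $H$ at $v_k$ thus go to $v_1$ and $v_{k-1}$, which proves the claim. Symmetrically, $v_{k-1}v_k\notin H$ for a back chord of index $k$.

If $i\le j$, then the path
\[
v_{j+1}\dots v_m\,v_i\dots v_j\,v_1\dots v_{i-1}
\]
has two more edges of $H$ than $Q$, which is impossible. So $W\cup\{v_1\}$ and $W'\cup\{v_m\}$ are disjoint, and at least $2-\df(U)$ of them have deficiency $0$. It follows that at least $2-\df(U)$ of the sets $W,W'$ are nonempty and have deficiency $0$. By symmetry, it suffices to find the required path in $\Gamma[W]$ when $W$ is such a set.

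In a digraph, take $v_2\dots v_jv_1$. In an undirected graph, we distinguish three cases.

\emph{Case 1: $v_1v_2\notin H$.} Since $d_H(v_1)=2$, there is a second front chord, of some index $k<j$. We have $k+1<j$, because $v_kv_{k+1}\notin H$ and $v_{j-1}v_j\in H$. The path $v_2\dots v_k\,v_1\,v_jv_{j-1}\dots v_{k+1}$ contains the four edges $v_{k-1}v_k$, $v_kv_1$, $v_1v_j$ and $v_jv_{j-1}$ of $H$.

\emph{Case 2: $v_{j-1}v_{j-2}\notin H$.} The best path $Q_j$ has the same back chords as $Q$, with the same indices, and it has the front chord $v_{j-1}v_j$ of index $j$. By the choice of $Q$, it has no front chord of larger index. It therefore defines the same set $W$, and Case 1 applies to it.

\emph{Case 3: $v_1v_2\in H$ and $v_{j-1}v_{j-2}\in H$.} As $H$ has no triangle, $j\ge4$. The cycle $v_1\dots v_jv_1$ then contains the four distinct edges $v_1v_2$, $v_{j-2}v_{j-1}$, $v_{j-1}v_j$ and $v_jv_1$ of $H$. Delete from it an edge outside $H$.
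\end{proof}

\subsection{Approximating \maxlf}\label{sec:main}

Given $0<\eps<1$, let $L=\lceil23/\eps\rceil$. Take $R$ from Lemma~\ref{lem:rounds}, and set
\[
\rho=4L+R+1,\qquad \eta=\frac1{2L},\qquad \Lambda=2\cdot5^{2\rho+1},\qquad w=16\beta\cdot5^\rho,
\]
where $\beta$ is given by Lemma~\ref{lem:dense} for $\eta$ and $\Lambda$. These constants depend only on $\eps$. Algorithm~\ref{alg} is a plain local search. The exchanges of Section~\ref{sec:exchange} and the cuts defined below occur only in its analysis.

\begin{algorithm}[h]
\caption{Approximation algorithm for \maxlf.}\label{alg}
\DontPrintSemicolon
\KwIn{A graph or digraph $G=(V,E)$ and $0<\eps<1$.}
\KwOut{A linear forest in $G$.}
$F_0\gets\emptyset$.\;
\While{the algorithm of Lemma~\ref{lem:search} returns an improvement $F^+$ of $F_0$}{$F_0\gets F^+$.\;}
\Return{the set obtained from $F_0$ by deleting one edge of each cycle}.\;
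\end{algorithm}

\begin{thm}\label{thm:main}
For every fixed $0<\eps<1$, Algorithm~\ref{alg} runs in polynomial time. Its approximation factor for \maxlf{} is $4/5-\eps$ in digraphs and $10/11-\eps$ in undirected graphs.
\end{thm}
\begin{proof}
\emph{Feasibility.} The set $F_0$ is always a packing, so the output is a linear forest.

\medskip\noindent\emph{Approximation factor.}
Let $F_0$ be the set at the end of the loop, so that $F_0$ has no $w$-narrow improvement. Let $H$ be a maximum linear forest. The output has at least $(1-1/L)|F_0|$ edges, so we may assume that $H\neq\emptyset$ and $|F_0|\le|H|$. Define $\Gamma$ and $\nu$ as in Section~\ref{sec:exchange}; then $\nu\le4|H|$. Let $F$ be given by Lemma~\ref{lem:rounds}.

We begin with the local optimality that $F$ inherits from $F_0$. A \emph{layered family} is a set $Y$ of at most $4\beta\log(2n)+8$ objects, each having an integer level and an \emph{anchor} in $V(\Gamma)$. We require that each level has at most four objects, and that objects whose anchors are at distance at most $2\rho+1$ have levels differing by at most $\beta$.

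\begin{cl}\label{cl:layered}
Let $Y$ be a layered family. Then $F$ has no improvement $F^+\subseteq E(\Gamma)$ such that every vertex of $V(F\sd F^+)$ is within distance $3L$ of an anchor.
\end{cl}
\begin{proof}
Suppose that $F^+$ exists, and let $F_0^+$ be the improvement of $F_0$ from Lemma~\ref{lem:rounds}(b). Let $S$ be the union of the balls of radius $\rho=3L+R+(L+1)$ around the anchors. Then $S$ satisfies (N1) for $F_0$ and $F_0^+$, and $|S|\le5^\rho|Y|\le w\log n$.

Assign each vertex of $S$ to an object whose ball contains it, and sort $S$ by the levels of these objects. Two adjacent vertices are assigned to objects whose anchors are at distance at most $2\rho+1$, so the two levels differ by at most $\beta$. The two vertices are therefore at most $4(\beta+1)5^\rho\le w$ positions apart. Thus $F_0^+$ is $w$-narrow, a contradiction.
\end{proof}

Call a path component of $F$ \emph{stable} if it has at most $L$ vertices and none of them is active for $F$. At most $2\nu/L$ path components are unstable.

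\begin{cl}\label{cl:stable}
Every stable path $P$ is a best path on $V(P)$, and $V(P)$ is closed.
\end{cl}
\begin{proof}
If $P$ were not best, then replacing it by a best path would be an exchange at a vertex of $P$. Now suppose that $e\in H$ uses an end port of a best path $Q$ on $V(P)$ and a port $x$ outside $V(P)$. Replace $P$ by $Q$ and add $e$. This creates no cycle, since $e$ joins two components.

If $d_F(x)<\capa(x)$, we obtain an improvement that contradicts Claim~\ref{cl:layered} for a single object anchored in $P$. If $d_F(x)=\capa(x)$, then some edge of $F\setminus H$ uses $x$, because $e\in H\setminus F$ does. Deleting that edge completes an exchange at a vertex of $P$, contrary to stability.
\end{proof}

We now cut the stable paths with $\df(V(P))\le1$, which we call \emph{split paths}. For each split path $P$, fix a best path $Q_P$ and segments as in Lemma~\ref{lem:ends}. The edges of $Q_P$ that have exactly one end in one of these segments are the \emph{cuts} of $P$. There are one or two cuts, and deleting them from $Q_P$ divides $V(P)$ into two or three \emph{parts}. Each of the segments is a part. Every part is given a cut as its \emph{owner}:
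\begin{itemize}
\item If $P$ has one cut, then this cut owns both parts.
\item If $P$ has two cuts $e,e'$, in this order along $Q_P$, then $e$ owns the first and the middle part, and $e'$ owns the last part. The port that $e'$ uses in the middle part is \emph{reserved}.
\end{itemize}
Let $N$ be the total number of cuts and $b$ the number of reserved ports. Put $\res(x)=1$ for a reserved port $x$, and $\res(x)=0$ for all other ports.

In $F$, replace each split path by one path on each of its parts. On the segments we use the paths from Lemma~\ref{lem:ends}, and on the remaining part, if any, we use the subpath of $Q_P$. Call the new paths \emph{strands}, and denote the resulting set by $F^*$. It satisfies
\begin{equation}\label{eq:res}
d_{F^*}(x)+\res(x)\le\capa(x)\qquad\text{for every port $x$.}
\end{equation}
A \emph{link} is an edge of $H\setminus F^*$ such that~\eqref{eq:res} is strict at both of its ports. Modify $F^*$ by the following operations for as long as possible.
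\begin{itemize}
\item \emph{Merge.} If a link joins two different strands with at most $L$ vertices each, add it. The resulting path is a strand.
\item \emph{Reroute.} If a link has both ends in one strand, then it closes that strand into a cycle. Add it, and delete an edge of the cycle that is not in $H$. The resulting path is a strand.
\end{itemize}
Both operations preserve~\eqref{eq:res} and increase $|F^*\cap H|$, so the process ends. From now on, $F^*$, strands and links refer to the final state. Each strand has at most $2L$ vertices, and its vertex set is a union of parts. If $\mu$ denotes the number of merges, then
\begin{equation}\label{eq:size}
|F^*|=|F|-N+\mu.
\end{equation}

The next claim is the only place where improvements of logarithmic size are needed.

\begin{cl}\label{cl:merges}
$\mu-N<\nu/L$.
\end{cl}
\begin{proof}
Let $X$ be the bipartite multigraph whose nodes are the cuts and the strands, with one edge for each part, joining its owner to the strand that contains it. The number of parts exceeds the number of strands by $\mu$, so $|E(X)|-|V(X)|=\mu-N$. Furthermore, $|V(X)|\le2\nu$, and all degrees are at most $2L\le\Lambda$.

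Anchor each strand at one of its vertices, and each cut at its first end along $Q_P$. Two nodes conflict if their anchors are at distance at most $2\rho+1$. A vertex anchors at most two nodes, so each node has at most $\Lambda$ conflicts.

Suppose that $\mu-N\ge\nu/L$. Then $|E(X)|\ge(1+\eta)|V(X)|>0$, and Lemma~\ref{lem:dense} gives a layered family $Y\subseteq V(X)$ that induces more than $|Y|$ edges. Let $\mathcal S$ be the set of strands in $Y$, and call a part \emph{chosen} if it lies in a strand of $\mathcal S$. Let $q$ be the number of chosen parts, and let $\mathcal C$ be the set of their owners. Then $q$ is the number of edges of $X$ at $\mathcal S$. More than $|\mathcal S|+|\mathcal C\cap Y|$ of these edges are induced by $Y$, and each cut in $\mathcal C\setminus Y$ accounts for at least one more. Hence
\[
q>|\mathcal S|+|\mathcal C|.
\]

We construct $F^+$ from $F$ in three steps. First, replace $P$ by $Q_P$ for every split path $P$ with a cut in $\mathcal C$. Second, delete the cuts in $\mathcal C$. Third, replace the edges inside the chosen parts by the strands of $\mathcal S$. A strand made of $k$ parts has $k-1$ more edges than the paths it replaces, so
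\[
|F^+|=|F|-|\mathcal C|+q-|\mathcal S|>|F|.
\]

To check feasibility, consider an edge of $F^+$ that meets a chosen part and does not belong to a strand of $\mathcal S$. It is a cut outside $\mathcal C$, so it does not own that part. The only possibility is that it is the second cut $e'$ of a split path $P$, and the chosen part is the middle part of $P$. There $e'$ uses a reserved port, which has room for it by~\eqref{eq:res}. The last part of $P$ is not chosen, since its owner $e'$ is not in $\mathcal C$. It is thus covered by a subpath of $Q_P$, and $e'$ is the only edge of $F^+$ joining it to other vertices. It follows that $F^+$ is a packing and that all of its new components are paths.

So $F^+$ is an improvement of $F$. Every vertex of $V(F\sd F^+)$ lies on a split path that meets a strand of $\mathcal S$, and hence it is within distance $3L$ of an anchor of $Y$. This contradicts Claim~\ref{cl:layered}.
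\end{proof}

We bound $|H|$ using the fact that few links remain.

\begin{cl}\label{cl:upper}
$|H|\le2|F^*|-|F^*\cap H|+b+8\nu/L$.
\end{cl}
\begin{proof}
A link joins two end ports of paths of $F^*$. By Claim~\ref{cl:stable} and~\eqref{eq:noclose}, it cannot use an end port of a stable path that was not split. Since no operation applies, every link uses an end port of an unstable path or of a strand with more than $L$ vertices. These paths are disjoint, and each of them has more than $L$ vertices or contains a vertex that is active for $F$. There are thus at most $2\nu/L$ of them, and at most $8\nu/L$ links.

Every other edge of $H\setminus F^*$ uses a port $x$ at which~\eqref{eq:res} holds with equality. As $d_H(x)\le\capa(x)$, such a port satisfies $d_{H\setminus F^*}(x)\le d_{F^*\setminus H}(x)+\res(x)$. Summing over these ports gives
\[
|H\setminus F^*|\le2|F^*\setminus H|+b+8\nu/L.
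\]
Adding $|F^*\cap H|$ to both sides proves the claim.
\end{proof}

On the other hand, Lemma~\ref{lem:ends} forces $F^*$ to contain many edges of $H$.

\begin{cl}\label{cl:lower}
$|F^*\cap H|+N-b\ge\mu+(2\kappa+1)(|H|-|F|)-18\nu/L$.
\end{cl}
\begin{proof}
Each split path $P$ contributes exactly $1$ to $N-b$, and its initial strands contain at least $\kappa(2-\df(V(P)))$ edges of $H$. The sum of these two contributions is at least
\[
(2\kappa+1)\left(1-\frac{\df(V(P))}2\right).
\]
For a stable path that is not split, this expression is at most $0$. Each merge adds one edge of $H$, and no operation deletes one. Therefore
\[
|F^*\cap H|+N-b\ge\mu+(2\kappa+1)\sum_{P\text{ stable}}\left(1-\frac{\df(V(P))}2\right).
\]
There are at least $\nu-|F|-2\nu/L$ stable paths, and their total deficiency is at most $2(\nu-|H|)$. The sum is thus at least $|H|-|F|-2\nu/L$. The claim follows because $2\kappa+1\le9$.
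\end{proof}

We now use Claim~\ref{cl:upper} with~\eqref{eq:size}, then Claim~\ref{cl:lower}, and finally Claim~\ref{cl:merges}:
\begin{align*}
|H|&\le2|F|+2\mu-N-\bigl(|F^*\cap H|+N-b\bigr)+8\nu/L\\
&\le2|F|+(\mu-N)-(2\kappa+1)(|H|-|F|)+26\nu/L\\
&\le2|F|-(2\kappa+1)(|H|-|F|)+27\nu/L.
\end{align*}
That is,
\[
(2\kappa+3)|F|\ge(2\kappa+2)|H|-27\nu/L.
\]
Since $\nu\le4|H|$ and $2\kappa+3\ge5$, we get $|F_0|=|F|\ge(\alpha-22/L)|H|$. The last step of the algorithm deletes at most $|F_0|/L\le|H|/L$ edges. The output therefore has at least $(\alpha-23/L)|H|\ge(\alpha-\eps)|H|$ edges.

\medskip\noindent\emph{Time complexity.}
A packing has at most $n$ edges, so at most $n$ improvements are made. Each search takes polynomial time by Lemma~\ref{lem:search}.
\end{proof}

\subsection{Approximating tours}

The passage from linear forests to tours is standard; see~\cite{Vis}.

\begin{cor}\label{cor:tours}
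For every fixed $\eps>0$, there are deterministic polynomial-time algorithms with factor $6/5+\eps$ for $(1,2)$-ATSP, factor $12/11+\eps$ for $(1,2)$-TSP, and factor $4/5-\eps$ for Max-$(0,1)$-ATSP.
\end{cor}
\begin{proof}
We may assume that $\eps<1$. Instances with $n<2/\eps$ are solved by enumeration. Otherwise, let $G$ consist of the edges of length (or weight) $1$, let $H$ be a maximum linear forest of $G$, and put $\gamma=\alpha-\eps/2$. By Theorem~\ref{thm:main}, we can find a linear forest with at least $\gamma|H|$ edges. Extend it to a tour arbitrarily, and let $\opt$ denote the optimum value.

In the minimization problems, an optimal tour has $2n-\opt$ edges of length $1$, so $|H|\ge2n-\opt-1$. As $\opt\ge n\ge2/\eps$, our tour has length at most
\[
2n-\gamma|H|\le2(1-\gamma)n+\gamma\,\opt+1\le(2-\gamma)\opt+1\le(2-\alpha+\eps)\opt.
\]
Here $2-\alpha$ equals $6/5$ in the asymmetric case and $12/11$ in the symmetric case.

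In the maximization problem, either $|H|\ge\opt$, or $\opt=n$ and $|H|=n-1$. In both cases our tour has weight at least $\gamma(1-1/n)\opt\ge(4/5-\eps)\opt$.
\end{proof}

\section{Conclusions}\label{sec:concl}

We improved the approximation factor of $(1,2)$-ATSP from $5/4$ to $6/5+\eps$, and that of $(1,2)$-TSP from $8/7$ to $12/11+\eps$, with one local search algorithm for linear forests. Three questions remain open.
\begin{enumerate}
\item We do not know whether the analysis of Algorithm~\ref{alg} is tight. The proof joins strands only at their ends. Attaching them to inner vertices of other paths may give better factors, but it can create short cycles.
\item The exponent of the running time depends heavily on $\eps$. Can the same factors be reached in time $f(\eps)\cdot n^{O(1)}$, or without the loss of $\eps$?
\item Our exchanges preserve the objective value because all edges count equally. Is there a version of Claim~\ref{cl:merges} for linear forests of maximum weight?
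\end{enumerate}

\end{document}
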